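\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathscr{P}}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title[Theories of theta functions to an arbitrary base]{A classification of the theories of theta functions to an arbitrary base}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The classical, cubic and quintic theta functions each obey an algebraic principle of multiplication and a system of differential equations. These two properties are shown to force modularity. If a formal series $f(q)$ is algebraically dependent with $f(q^{N})$ for a single $N\ge 2$, and satisfies any algebraic differential equation, then $f$ is an algebraic function of $q$ or of the modular invariant $j(q)$. This extends the theorem of Becker and Bergweiler on B\"ottcher functions from rational maps to all algebraic correspondences. The homogeneous version of the problem leads to algebraic multiples of modular forms of rational weight. As a consequence, the limit of a two-term algebraic mean iteration of order at least two is algebraic, or satisfies no algebraic differential equation, or is an algebraic multiple of a rational power of an elliptic period. In the last case the iteration is a modular equation.
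\end{abstract}

\maketitle

\section{Introduction} \label{s1}
For $|q|<1$, put $\theta_{3}(q)=\sum_{n\in\Z}q^{n^{2}}$ and $\theta_{4}(q)=\theta_{3}(-q)$. Gauss and Jacobi knew the duplication formulas
\begin{align} \label{dup}
\theta_{3}^{2}(q^{2})=\frac{\theta_{3}^{2}(q)+\theta_{4}^{2}(q)}{2},\qquad \theta_{4}^{2}(q^{2})=\theta_{3}(q)\theta_{4}(q),
\end{align}
which parameterize the arithmetic-geometric mean. Jacobi also found an algebraic differential equation of order three for these functions. Its best known form is Ramanujan's system for the Eisenstein series $E_{2},E_{4},E_{6}$. J.~M. and P.~B. Borwein \cite{BB2} discovered cubic theta functions $a(q),b(q)$ with the triplication formulas
\begin{align} \label{trip}
a(q^{3})=\frac{a(q)+2b(q)}{3},\qquad b^{3}(q^{3})=\frac{b(q)\bigl(a^{2}(q)+a(q)b(q)+b^{2}(q)\bigr)}{3}.
\end{align}
Huber \cite{Hu} built a quintic theory on two functions of weight $1/5$, whose quotient is the Rogers--Ramanujan continued fraction. With $A=A(q^{5})$ and $B=B(q^{5})$, they satisfy
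\begin{align} \label{pent}
\begin{split}
A^{5}(q)&=A^{5}-3A^{4}B+4A^{3}B^{2}-2A^{2}B^{3}+AB^{4},\\
B^{5}(q)&=B^{5}+3B^{4}A+4B^{3}A^{2}+2B^{2}A^{3}+BA^{4},
\end{split}
\end{align}
together with a coupled system of differential equations.

Each of these theories thus has a principle of multiplication and a differential equation. Either attribute is easy to obtain alone. In particular, for any algebraic power series $\varphi(z)=z^{N}+\cdots$ with $N\ge2$, B\"ottcher's theorem supplies a series with $f(q^{N})=\varphi(f(q))$. The known transcendental examples with both attributes all come from modular forms, and one may ask whether there are others, attached to a different group or to no discrete group at all. The purpose of this paper is to show that there are none.

Let $\PP=\bigcup_{n\ge1}\C((q^{1/n}))$ be the field of formal Puiseux series, and let $j(q)=q^{-1}+744+\cdots$ be the modular invariant. A series is \emph{differentially algebraic} if it satisfies a nontrivial polynomial differential equation, and \emph{hypertranscendental} otherwise.

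\begin{thm} \label{main}
Let $N\ge2$ be an integer, and let $f\in\PP$ be a nonconstant series such that
\begin{align} \label{mult}
P\bigl(f(q),f(q^{N})\bigr)=0
\end{align}
for some nonzero $P\in\C[X,Y]$. Then $f$ is differentially algebraic if and only if it is algebraic over $\C(q)$ or over $\C(j(q))$.
\end{thm}

Nothing is assumed about the convergence or the coefficients of $f$, the shape of $P$, or the order of the differential equation. Most equations \eqref{mult} can be decided at sight.

\begin{cor} \label{degree}
Suppose that $P$ in \eqref{mult} is irreducible and that $\deg_{X}P/\deg_{Y}P$ is neither $1$ nor $N$. Then $f$ is hypertranscendental.
\end{cor}

For example, the series $f=q+\cdots$ with $f(q^{2})+f^{3}(q^{2})=f^{2}(q)$ is hypertranscendental.

Ritt \cite{Ri} determined the differentially algebraic Poincar\'e functions of rational maps, and Becker and Bergweiler \cite{BeBe} treated the other conjugating functions. Their theorem on B\"ottcher functions is the case $\deg_{Y}P=1$ of Theorem \ref{main}, in which $j$ does not occur. Rational maps with differential invariants were classified by Buium and Zimmerman \cite{BZ} and by Casale \cite{Ca}. For linear equations in $f(q),f(q^{N}),f(q^{N^{2}}),\ldots$ over $\C(q)$, Adamczewski, Dreyfus and Hardouin \cite{ADH} proved that every transcendental solution is hypertranscendental. In the direction of modularity, Cummins and Gannon \cite{CG} characterized Hauptmoduln by infinitely many modular equations of a prescribed form. If $f$ is already known to be automorphic for a Fuchsian lattice, or if the correspondence is unramified, one can appeal to Margulis's commensurator theorem \cite{Ma,SM}. In Theorem \ref{main} the correspondence may ramify arbitrarily, and the discreteness of the monodromy has to be proved.

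Theorem \ref{main} governs quotients of theta functions. The next result governs the theta functions themselves.

\begin{thm} \label{weight}
Let $f\in\PP$ be a nonconstant solution of \eqref{mult}, and let $K$ be the algebraic closure of $\C(f)$ in $\PP$. Let $F\in\PP$ be nonzero, with $F(q^{N})/F(q)\in K$. Suppose that $F$ is differentially algebraic with respect to $d/df$. Then either $F\in K$, or else $j(q)\in K$ and
\begin{align*}
F\in E_{4}^{k/4}(q)\,K\qquad\text{for some nonzero } k\in\Q.
\end{align*}
\end{thm}

Here $f$ itself is not assumed to be differentially algebraic. Together, the two theorems classify all systems patterned on \eqref{dup}--\eqref{pent}.

\begin{cor} \label{theory}
Let $g_{1},\ldots,g_{s}\in\PP$ be nonzero and differentially algebraic. Suppose that their quotients generate a field of transcendence degree one over $\C$, and that each $g_{i}(q^{N})/g_{1}(q)$ is algebraic over this field. Then either every $g_{i}$ is algebraic over $\C(q)$, or there is a weight $k\in\Q$ such that every $g_{i}/E_{4}^{k/4}$ is algebraic over $\C(j(q))$.
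\end{cor}

Our last result concerns the problem, studied at length in \cite[Chapter 8]{BB1}, of identifying the limits of mean iterations. Let $M_{1}(a,b)$ and $M_{2}(a,b)$ be distinct algebraic functions, homogeneous of degree one and holomorphic near $(1,1)$, with $M_{i}(1,1)=1$. Put
\begin{align} \label{iter}
a_{n+1}=M_{1}(a_{n},b_{n}),\qquad b_{n+1}=M_{2}(a_{n},b_{n}),\qquad s_{n}=1-b_{n}/a_{n}.
\end{align}
The iteration has \emph{order} $N$ if $s_{n+1}=cs_{n}^{N}+\cdots$ with $c\ne0$. The order is at least two whenever both means are symmetric. If $N\ge2$ and $s$ is small, the sequences starting from $(a_{0},b_{0})=(1,1-s)$ have a common limit $L(s)$.

\begin{thm} \label{agm}
Suppose that \eqref{iter} has order $N\ge2$, and that $L(s)$ is neither algebraic nor hypertranscendental. Then there are algebraic functions $R(s)$ and $J(s)$, with $J(0)=\infty$, and a nonzero rational number $k$ such that
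\begin{align*}
L(s)=R(s)\cdot{}_{2}F_{1}\Bigl(\frac1{12},\frac5{12};1;\frac{1728}{J(s)}\Bigr)^{k}.
\end{align*}
Moreover, $J(s_{n})$ and $J(s_{n+1})$ satisfy the classical modular equation of degree $N$. This case does not arise if $M_{1}$ and $M_{2}$ are rational.
\end{thm}

In Section \ref{s2}, we reduce an arbitrary differential equation for $f$ to a Schwarzian equation. Section \ref{s3} describes the action of $q\mapsto q^{N}$ on abelian integrals. Theorem \ref{main} is proved in Section \ref{s4}, where harmonic maps to hyperbolic space and to trees show that the monodromy is rational and virtually integral. This use of harmonic maps is modelled on the work of Gromov and Schoen \cite{GS} and Corlette and Simpson \cite{CS}, with \eqref{mult} as the source of rigidity. Theorem \ref{weight} is proved in Section \ref{s5}, and the applications are given in Section \ref{s6}. We do not treat relations \eqref{mult} in which $q$ appears explicitly, or iterations in three or more independent variables.

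\section{Reduction to the Schwarz derivative} \label{s2}
The field $\PP$ is algebraically closed. It carries the automorphism $\sigma g(q)=g(q^{N})$ and the derivation $\delta=q\,d/dq$, which satisfy
\begin{align} \label{comm}
\delta\sigma=N\sigma\delta.
\end{align}
The following observation will be used throughout.

\begin{lem} \label{eigen}
If $g\in\PP$ is nonzero and $\sigma g=\lambda g$ with $\lambda\in\C$, then $\lambda=1$ and $g$ is constant.
\end{lem}

\begin{proof}
Since $\sigma$ multiplies orders by $N$, the order of $g$ is zero. Comparing constant terms gives $\lambda=1$. The same argument applied to $g-g(0)$ shows that this series is zero.
\end{proof}

Let $f$ be a nonconstant solution of \eqref{mult}, and let $K$ be the algebraic closure of $\C(f)$ in $\PP$. Then $K$ is algebraically closed and $\sigma K\subset K$. Replacing $q$ by $q^{n}$ affects neither the hypotheses nor the conclusions of Theorems \ref{main} and \ref{weight}, because $j(q^{n})$ and $E_{4}(q^{n})/E_{4}(q)$ are algebraic over $\C(j(q))$. We therefore assume that $f\in\C((q))$. Subtracting the constant term from $f$ and taking a suitable multiple of a rational power, we obtain an element
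\begin{align*}
x=q+O(q^{2})\in K\cap\C[[q]].
\end{align*}
Then $\sigma x=\varphi(x)$, where $\varphi(z)=z^{N}+\cdots$ is an algebraic, and hence convergent, power series. The equation $x(q^{N})=\varphi(x(q))$ determines the coefficients of $x$ recursively, and it has a convergent solution $q+O(q^{2})$ by B\"ottcher's theorem \cite[Theorem 9.1]{Mi}. So $x$ converges near $q=0$, as does every element of $K$.

Let $\partial=d/dx$, which preserves $K$, and define
\begin{align*}
y=\delta x,\qquad u=\frac{\partial y}{y},\qquad S=\partial u+\frac{u^{2}}{2},\qquad E=K(y,\delta y,\delta^{2}y,\ldots).
\end{align*}
Thus $\delta=y\partial$. If $q=e^{2\pi i\tau}$, the Schwarz derivative $\{\tau,x\}$ equals $-S$. By \eqref{comm},
\begin{align} \label{sy}
\sigma y=N^{-1}\varphi'(x)\,y,
\end{align}
so $E$ is stable under both $\sigma$ and $\delta$. The series $f$ is differentially algebraic precisely when $E$ has finite transcendence degree over $\C$.

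The next theorem is a form of Lie's bound for transformation groups in one variable, which also underlies \cite{Ca}. Lemma \ref{eigen} allows a direct proof.

\begin{thm} \label{schwarz}
Suppose that $E$ has finite transcendence degree $n$ over $\C$. Then $n\le3$ and $S\in K$. If $n=3$, there are derivations $v_{1},v_{2}$ of $E$, with common kernel $K$, such that
\begin{align} \label{sl2}
[\delta,v_{1}]=\delta,\qquad[\delta,v_{2}]=2v_{1},\qquad v_{1}\sigma=\sigma v_{1},\qquad v_{2}\sigma=N^{-1}\sigma v_{2}.
\end{align}
\end{thm}

\begin{proof}
Let $\dd:E\to\Omega_{E/\C}$ be the K\"ahler differential. The map $\sigma$ acts semilinearly on differential forms and commutes with $\dd$. The Lie derivative $\mathcal{L}$ along $\delta$ satisfies $\mathcal{L}\sigma=N\sigma\mathcal{L}$. Put
\begin{align*}
\omega_{0}=y^{-1}\dd x,\qquad\omega_{i}=\mathcal{L}^{i}\omega_{0}.
\end{align*}
By \eqref{sy}, $\sigma\omega_{0}=N\omega_{0}$, and hence
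\begin{align} \label{om}
\sigma\omega_{i}=N^{1-i}\omega_{i}.
\end{align}
The elements $x,\delta x,\ldots,\delta^{n-1}x$ form a transcendence basis of $E$, and $\omega_{0},\ldots,\omega_{i}$ have the same span as $\dd x,\ldots,\dd\delta^{i}x$. So $\omega_{0},\ldots,\omega_{n-1}$ is a basis of $\Omega_{E/\C}$. Write
\begin{align*}
\omega_{n}=\sum_{i<n}a_{i}\omega_{i},\qquad\dd\omega_{k}=\sum_{i<l<n}c_{il}^{k}\,\omega_{i}\wedge\omega_{l}.
\end{align*}
By \eqref{om}, $\sigma a_{i}=N^{i-n}a_{i}$ and $\sigma c_{il}^{k}=N^{i+l-k-1}c_{il}^{k}$. Lemma \ref{eigen} shows that $\omega_{n}=0$, and that $c_{il}^{k}$ is a constant which vanishes unless $k=i+l-1$.

Let $e_{0},\ldots,e_{n-1}$ be the dual basis of derivations, and put $v_{i}=(-1)^{i}i!\,e_{i}$. Then $[v_{i},v_{l}]$ is a constant multiple of $v_{i+l-1}$ if $1\le i+l\le n$, and is zero if $i+l>n$. Since $\omega_{0}(\delta)=1$ and $\mathcal{L}$ commutes with contraction by $\delta$, we have $v_{0}=\delta$. From $\omega_{k+1}(e_{l})=-\omega_{k}([\delta,e_{l}])$ we obtain $[v_{0},v_{l}]=lv_{l-1}$. The Jacobi identity gives
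\begin{align} \label{jacobi}
[v_{0},[v_{i},v_{l}]]=i[v_{i-1},v_{l}]+l[v_{i},v_{l-1}],
\end{align}
and induction on $i+l$ yields $[v_{i},v_{l}]=(l-i)v_{i+l-1}$ for $1\le i+l\le n$. If $n\ge4$, then $[v_{2},v_{n-1}]=0$, and \eqref{jacobi} becomes
\begin{align*}
0=\bigl(2(n-2)+(n-1)(n-4)\bigr)v_{n-1}=n(n-3)v_{n-1},
\end{align*}
which is false. So $n\le3$, and $\omega_{3}=0$.

For $g\in E$, write $\langle g\rangle=\dd g-(\partial g)\,\dd x$. Then $\mathcal{L}\langle g\rangle=y\langle\partial g\rangle$, and we find in turn
\begin{align*}
\omega_{1}=y^{-1}\langle y\rangle,\qquad\omega_{2}=y\langle u\rangle,\qquad\omega_{3}=y^{2}\langle S\rangle.
\end{align*}
Hence $\dd S$ is a multiple of $\dd x$, which means that $S\in K$. If $n=3$, then for the same reason $v_{1}g=v_{2}g=0$ holds precisely for $g\in K$. The last two relations in \eqref{sl2} follow from \eqref{om} and $\dd\sigma=\sigma\dd$.
\end{proof}

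\section{Multiplication of abelian integrals} \label{s3}
For $g\in\PP$, we now write $dg=(\delta g)\,dq/q$. The map $\sigma$ acts on $\PP\,dq/q$ by $\sigma(g\,dq/q)=N(\sigma g)\,dq/q$, and Lemma \ref{eigen} takes the form
\begin{align} \label{eigform}
\alpha\ne0,\quad\sigma\alpha=\lambda\alpha\qquad\Longrightarrow\qquad\lambda=N,\quad\alpha\in\C\,\frac{dq}{q}.
\end{align}

The field $K$ is a union of function fields $\C(X)$ of compact Riemann surfaces, and $\Omega_{K}=K\,dx$ is the union of their spaces of meromorphic differentials. Let $H$ be the direct limit of the spaces $H^{1}(X^{\circ},\R)$, where $X$ runs over these surfaces and $X^{\circ}$ over the complements of their finite subsets. The transition maps are injective, and $\sigma$ acts on $H$ by pullback.

Call $\alpha\in\Omega_{K}$ \emph{normalized} if it has at most simple poles and its residues are purely imaginary. This condition does not depend on the surface on which $\alpha$ is viewed.

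\begin{lem} \label{class}
The map $\alpha\mapsto[\re\alpha]$ is an $\R$-linear, $\sigma$-equivariant bijection from the normalized differentials to $H$. In particular, $\sigma$ has no real eigenvalue on $H$ except possibly $N$.
\end{lem}

\begin{proof}
Let $X$ have genus $g$, and let $X^{\circ}$ omit $r\ge1$ points. The normalized differentials on $X$ that are regular on $X^{\circ}$ form a space of real dimension $2g+r-1=\dim H^{1}(X^{\circ},\R)$. If all periods of $\re\alpha$ vanish, then the residues of $\alpha$ vanish. So $\alpha$ is holomorphic with purely imaginary periods, and is zero. The map commutes with pullback, and the last claim follows from \eqref{eigform}.
\end{proof}

\begin{lem} \label{abel}
Let $\beta\in\Omega_{K}$.
\begin{enumerate}
\item If $\sigma\beta-\lambda\beta\in dK$ for some real $\lambda\ne N$, then $\beta\in dK$.
\item Suppose that, for some $m\in K^{\times}$ and $\kappa\in\C$,
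\begin{align} \label{cob}
\sigma\beta-\beta=\frac{dm}{m}-\kappa\,\frac{d\varphi'(x)}{\varphi'(x)}.
\end{align}
If $\kappa\in\Q$, then $\beta=dg/g$ for some $g\in K^{\times}$. If $\kappa\notin\Q$, then $u\in K$.
\end{enumerate}
\end{lem}

\begin{proof}
For a $\Q$-linear map $\ell:\C\to\R$, let $\psi_{\ell}\in H$ be the class $\gamma\mapsto\ell\bigl(\int_{\gamma}\beta\bigr)$. In (1), we have $\sigma\psi_{\ell}=\lambda\psi_{\ell}$, so $\psi_{\ell}=0$ for every $\ell$ by Lemma \ref{class}. Thus $\beta$ has no periods, and is exact.

We turn to (2). Every $\beta\in\Omega_{K}$ determines a unique differential $\beta^{*}$, with zero residues and purely imaginary periods, such that $\beta-\beta^{*}$ has at most simple poles. By uniqueness, $\beta\mapsto\beta^{*}$ commutes with pullback. Equation \eqref{cob} gives $\sigma\beta^{*}=\beta^{*}$, so $\beta^{*}=0$ by \eqref{eigform}. Hence $\beta$ has at most simple poles.

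Suppose that $\kappa\in\Q$. If $\ell(2\pi i)=0$, then $\sigma\psi_{\ell}=\psi_{\ell}$, so $\psi_{\ell}=0$. The periods of $\beta$ therefore lie in $2\pi i\Q$. For a suitable positive integer $e$, the function $\exp(e\int\beta)$ is meromorphic, and we take for $g$ an $e$th root of it in $K$.

If $\kappa\notin\Q$, choose $\ell$ with $\ell(2\pi i)=0$ and $\ell(2\pi i\kappa)=1$, and let $\alpha$ be the normalized differential representing $\psi_{\ell}$. The differential $\eta=(2\pi i)^{-1}d\varphi'(x)/\varphi'(x)$ is normalized and has integer periods. By \eqref{cob}, $\sigma\psi_{\ell}-\psi_{\ell}=-[\re\eta]$, and so $\sigma\alpha-\alpha=-\eta$. By \eqref{sy}, $2\pi i\alpha+dy/y$ is fixed by $\sigma$, and therefore vanishes. Since $dy/y=u\,dx$, we conclude that $u\in K$.
\end{proof}

\section{Monodromy and the modular group} \label{s4}
In this section $f$ is differentially algebraic, so that $S\in K$. Choose a compact Riemann surface $X$ with
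\begin{align*}
\C(x,S)\subset\C(X)\subset K\cap\C((q)).
\end{align*}
The expansions in $q$ single out a point $o\in X$ at which $q$ is a local coordinate. Let $X^{\circ}\subset X\setminus\{o\}$ be the complement of a finite set, chosen so that $x$ is a local coordinate and $S$ is regular at each point of $X^{\circ}$. Since $\{\tau,x\}=-S$, the function $\tau=(2\pi i)^{-1}\log q$ continues to a meromorphic function on the universal cover $\widetilde{X}$ of $X^{\circ}$. It has a monodromy representation
\begin{align*}
\rho:\pi_{1}(X^{\circ})\to PGL_{2}(\C),\qquad\tau\circ\gamma=\rho(\gamma)\circ\tau.
\end{align*}
The image $\Gamma$ is finitely generated, and the loop around $o$ gives the element $T:z\mapsto z+1$.

Let $Y$ be the surface whose function field is generated by $\C(X)$ and $\sigma\C(X)$. The inclusion and $\sigma$ define finite maps $p_{1},p_{2}:Y\to X$. Near the distinguished point of $Y$ they are given by $p_{1}(q)=q$ and $p_{2}(q)=q^{N}$. Let $Y^{\circ}$ be the set where both maps are unramified and take values in $X^{\circ}$, and let $\widetilde{Y}$ be its universal cover. We lift $p_{1},p_{2}$ to maps $\widetilde{Y}\to\widetilde{X}$ which, in the coordinate $\tau$ on a half-plane $\im\tau>C$, are $\tau\mapsto\tau$ and $\tau\mapsto N\tau$. By analytic continuation $\tau\circ p_{2}=N\cdot(\tau\circ p_{1})$ on all of $\widetilde{Y}$. Hence, with $D:z\mapsto Nz$,
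\begin{align} \label{conj}
\rho(p_{2*}\gamma)=D\,\rho(p_{1*}\gamma)\,D^{-1},\qquad\gamma\in\pi_{1}(Y^{\circ}).
\end{align}

\begin{thm} \label{small}
If $\Gamma$ is not Zariski dense in $PGL_{2}(\C)$, then $q\in K$.
\end{thm}

\begin{proof}
The Zariski closure of $\Gamma$ contains all translations. Since it is a proper subgroup, the translations form its unipotent radical, and it fixes $\infty$. Thus $\tau\circ\gamma=\chi(\gamma)\tau+\psi(\gamma)$ for a character $\chi$. By \eqref{conj}, the composite of $\chi$ with any homomorphism $\C^{\times}\to\R$ is a class in $H$ fixed by $\sigma$, and it vanishes by Lemma \ref{class}. So $\chi$ has finite order. It is trivial on the loop around $o$, so we may replace $X$ by the corresponding cover and assume that $\chi=1$.

Now $\psi$ is a homomorphism to $\C$. For each $\Q$-linear map $\ell:\C\to\R$, equation \eqref{conj} shows that $\sigma$ multiplies the class $\ell\circ\psi$ by $N$. By \eqref{eigform}, its normalized representative is $c\,d\tau$ for a constant $c$. The residue at $o$ shows that $c$ is real, and the period around $o$ shows that $c=\ell(1)$. Taking $\ell(1)=1$, we see that $d\tau$ is a meromorphic differential on $X$ with at most simple poles. Taking $\ell(1)=0$, we see that $\psi$ has rational values. So some positive power of $q=e^{2\pi i\tau}$ is a meromorphic function on $X$.
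\end{proof}

\begin{thm} \label{large}
If $\Gamma$ is Zariski dense in $PGL_{2}(\C)$, then $j(q)\in K$.
\end{thm}

The proof of Theorem \ref{large} rests on three lemmas, in which $\Gamma$ is assumed to be Zariski dense. Let $\HH$ be the upper half-plane, and let $\HH^{3}=\{(z,r):z\in\C,\ r>0\}$ carry the metric $(|dz|^{2}+dr^{2})/r^{2}$. A representation of the free group $\pi_{1}(X^{\circ})$ in $PGL_{2}(\C)$ lifts to $SL_{2}(\C)$. An equivariant map $\widetilde{X}\to\HH^{3}$ is then the same as a Hermitian metric of determinant one on the associated flat bundle. We call the map \emph{moderate} if, in sectors at each puncture with local coordinate $w$, every nonzero flat section $v$ satisfies $\log\|v\|=o(\log|w|)$. For harmonic metrics, this says that the metric is tame and induces the trivial filtrations. We use the following case of Simpson's correspondence \cite{Si}; see also \cite[Part 5]{TM}.

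\begin{thm}[Simpson] \label{simpson}
Every Zariski dense representation in $PGL_{2}(\C)$ of the fundamental group of a punctured compact Riemann surface admits exactly one moderate equivariant harmonic map from the universal cover to $\HH^{3}$.
\end{thm}

Moderate harmonic maps remain so after deleting points and pulling back by finite maps.

\begin{lem} \label{rational}
The function $\tau$ maps $\widetilde{X}$ into $\HH$, and $\Gamma\subset PGL_{2}^{+}(\Q)$.
\end{lem}

\begin{proof}
Let $\iota$ be any automorphism of the field $\C$. The conjugate representation $\rho^{\iota}$ is Zariski dense. Let $h$ be its moderate harmonic map. Since $T$ and $D$ are rational, $\rho^{\iota}$ satisfies \eqref{conj} and sends the loop around $o$ to $T$. The maps $h\circ p_{2}$ and $D\circ h\circ p_{1}$ are moderate, harmonic and equivariant for $\rho^{\iota}\circ p_{2*}$. This representation is Zariski dense, because the image of $p_{2*}$ has finite index. By uniqueness the two maps agree. For $\im\tau>C$, we obtain
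\begin{align*}
h(N\tau)=Dh(\tau),\qquad h(\tau+1)=Th(\tau).
\end{align*}
It follows that $h(\tau+kN^{-n})=D^{-n}T^{k}D^{n}h(\tau)$ for all $k\in\Z$ and $n\ge0$. By continuity, $h$ commutes with all real translations. Therefore
\begin{align*}
h(s+it)=\bigl(s+a(t),r(t)\bigr),\qquad a(Nt)=Na(t),\quad r(Nt)=Nr(t).
\end{align*}
For a map of this form, the harmonic map equations are the Euler--Lagrange equations of $(1+|a'|^{2}+r'^{2})/r^{2}$. They have the first integrals
\begin{align*}
\frac{a'}{r^{2}}\qquad\text{and}\qquad\frac{|a'|^{2}+r'^{2}-1}{r^{2}}.
\end{align*}
Both are multiplied by $N^{-2}$ when $t$ is replaced by $Nt$, so both vanish. Hence $a$ is constant and $r'=\pm1$, and the scaling relations force $a=0$ and $r=t$.

Write $h=(z,r)$ on all of $\widetilde{X}$. Harmonic maps are real analytic, so $z$ is real and $z+ir$ is holomorphic everywhere. Thus $z+ir=\tau$, and $\tau$ takes values in $\HH$. The image of $h$ is open in the vertical half-plane over $\R$, which we identify with $\HH$. Each $\rho^{\iota}(\gamma)$ therefore preserves this half-plane, and acts on it holomorphically because $\tau\circ\gamma$ is holomorphic. So $\rho^{\iota}(\gamma)\in PGL_{2}^{+}(\R)$ and $\tau\circ\gamma=\rho^{\iota}(\gamma)\circ\tau$. Hence $\rho^{\iota}=\rho$. As $\iota$ was arbitrary, $\Gamma$ is rational.
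\end{proof}

\begin{lem} \label{local}
At every puncture of $X^{\circ}$, the local monodromy is unipotent or has finite order.
\end{lem}

\begin{proof}
Loops around a puncture can be made arbitrarily short in the hyperbolic metric of a punctured disc. By Lemma \ref{rational} and the Schwarz--Pick lemma, no local monodromy is hyperbolic. Let $\Sigma\subset X$ be the set of punctures at which it is elliptic of infinite order, and suppose that $\Sigma$ is nonempty. By \eqref{conj}, $p_{1}^{-1}\Sigma=p_{2}^{-1}\Sigma$.

The line element $|d\tau|/\im\tau$ descends to $X^{\circ}$, and its pullbacks by $p_{1}$ and $p_{2}$ agree. For $\xi\in X^{\circ}$, let $\Delta(\xi)$ be the infimum of the lengths of paths in $X$ from $\xi$ to $\Sigma$. This is finite. Indeed, let $w$ be a local coordinate at a point of $\Sigma$, and let $\tau_{0}\in\HH$ be the fixed point of the local monodromy. The bounded function $(\tau-\tau_{0})/(\tau-\overline{\tau}_{0})$ then has the form $w^{\nu}g(w)$, with $0<\nu<1$ and $g$ holomorphic at $0$, so radial paths have finite length.

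Paths lift through the finite branched covers $p_{1}$ and $p_{2}$, with any prescribed initial point. Hence $\Delta\circ p_{1}$ and $\Delta\circ p_{2}$ both equal the distance in $Y$ to $p_{1}^{-1}\Sigma$. Near $o$ this says that $\Delta(q)=\Delta(q^{N})$. But $o\notin\Sigma$, and the metric has a complete cusp at $o$, so $\Delta(q)\to\infty$ as $q\to0$. This is a contradiction.
\end{proof}

Let $\mathscr{T}$ be the Bruhat--Tits tree of $PGL_{2}(\Q_{p})$, where $p$ is a prime. We need the following facts about harmonic, that is, locally energy minimizing, maps from Riemann surfaces to $\mathscr{T}$; see \cite{GS} and \cite{CS}.

\begin{thm}[Gromov--Schoen] \label{gs}
If a Zariski dense representation of $\pi_{1}(X^{\circ})$ in $PGL_{2}(\Q_{p})$ admits a Lipschitz equivariant map $\widetilde{X}\to\mathscr{T}$ of finite energy on $X^{\circ}$, then it admits an equivariant harmonic map of finite energy. Harmonic maps to $\mathscr{T}$ are locally Lipschitz, their Hopf differentials are holomorphic, and the distance between two of them is a subharmonic function.
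\end{thm}

Along a Lipschitz path in $\mathscr{T}$, the speed is almost everywhere the absolute value of the derivative of the distance to any given point $m\in\mathscr{T}$. So the Hopf differential of a harmonic map $h$ is given, in a local coordinate $w$ and for any $m$, by
\begin{align} \label{hopf}
\Phi_{h}=\Bigl(\frac{\partial}{\partial w}\dist(h,m)\Bigr)^{2}dw^{2}\qquad\text{almost everywhere}.
\end{align}
The energy density of $h$ is a constant multiple of $|\Phi_{h}|$.

\begin{lem} \label{bounded}
For every prime $p$, the group $\Gamma$ lies in a compact subgroup of $PGL_{2}(\Q_{p})$.
\end{lem}

\begin{proof}
By Lemma \ref{local}, each local monodromy fixes a point of $\mathscr{T}$. So there is a Lipschitz equivariant map which is locally constant above a neighborhood of the punctures. It has finite energy, and Theorem \ref{gs} gives a harmonic map $h$ of finite energy.

By \eqref{conj}, the harmonic maps $h_{1}=D\circ h\circ p_{1}$ and $h_{2}=h\circ p_{2}$ are equivariant for the same representation. Hence $g=\dist(h_{1},h_{2})$ is a subharmonic function on $Y^{\circ}$ with finite Dirichlet integral. Choose compactly supported cutoff functions $\chi_{n}\uparrow1$ on $Y^{\circ}$ whose Dirichlet integrals tend to zero. Then $\int\nabla\chi_{n}\cdot\nabla g\to0$, so the Laplacian of $g$, a positive measure, has total mass zero. A harmonic function with finite Dirichlet integral extends across the punctures. Thus $g$ is a constant $c$.

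If $c=0$, then $h_{1}=h_{2}$. If $c>0$, fix a point of $\widetilde{Y}$ and let $m$ be the midpoint of its two images. Near this point $m$ separates $h_{1}$ from $h_{2}$, so $\dist(h_{1},m)+\dist(h_{2},m)=c$. In either case \eqref{hopf} gives $\Phi_{h_{1}}=\Phi_{h_{2}}$, that is, $p_{1}^{*}\Phi_{h}=p_{2}^{*}\Phi_{h}$.

The holomorphic differential $\Phi_{h}$ is integrable on $X^{\circ}$, and so is meromorphic at $o$. Writing $\Phi_{h}=\phi(q)(dq/q)^{2}$ there, we have $\phi=N^{2}\sigma\phi$. By Lemma \ref{eigen}, $\Phi_{h}=0$. So $h$ is constant, and $\Gamma$ fixes a point of $\mathscr{T}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{large}]
The finitely generated group $\Gamma\subset PGL_{2}^{+}(\Q)$ lies in $PGL_{2}(\Z_{p})$ for all but finitely many $p$. By Lemma \ref{bounded}, a subgroup of finite index does so for all $p$, and therefore lies in $PSL_{2}(\Z)$. A further subgroup of finite index lies in the principal congruence subgroup of level two. The Legendre modular function $\lambda(\tau)$ is then single-valued and holomorphic on a finite cover of $X^{\circ}$. It omits the values $0$ and $1$, so it is meromorphic at the punctures by Picard's theorem. Hence $\lambda(\tau)$, and with it $j(q)$, is algebraic over $\C(x)$.
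\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $f$ is differentially algebraic, then $K$ contains $q$ or $j(q)$ by Theorems \ref{schwarz}, \ref{small} and \ref{large}. Since $K$ has transcendence degree one, $f$ is algebraic over $\C(q)$ or $\C(j(q))$. The converse holds because $q$ and $j(q)$ are differentially algebraic.
\end{proof}

\section{Theta functions of rational weight} \label{s5}
We now drop the assumption that $f$ is differentially algebraic. Let $F$ be as in Theorem \ref{weight}, and write $\sigma F=mF$ with $m\in K^{\times}$. Since $dx/df\in K$, the field $K(F,\partial F,\partial^{2}F,\ldots)$ has finite transcendence degree. For $n\ge1$, put
\begin{align*}
w_{n}=\delta^{n-1}(\delta F/F),\qquad\mu_{n}=\delta^{n-1}(\delta m/m)\in E.
\end{align*}
By \eqref{comm},
\begin{align} \label{wn}
N^{n}\sigma w_{n}=w_{n}+\mu_{n}.
\end{align}
By Lemma \ref{eigen}, $w_{n}$ is the only solution of \eqref{wn} in $\PP$. The first step is of a kind familiar from the Galois theory of difference equations \cite{HS}.

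\begin{lem} \label{some}
There is an $n\ge1$ with $w_{n}\in E$.
\end{lem}

\begin{proof}
The field $E'=E(w_{1},w_{2},\ldots)$ has finite transcendence degree over $E$. In $\Omega_{E'/E}$, equation \eqref{wn} gives $\sigma\,\dd w_{n}=N^{-n}\dd w_{n}$. Take the least $n$ for which there is a relation $\dd w_{n}=\sum_{i<n}a_{i}\,\dd w_{i}$. Then $\sigma a_{i}=N^{i-n}a_{i}$, so every $a_{i}$ vanishes, and $w_{n}$ is algebraic over $E$.

By \eqref{wn}, $\sigma w_{n}$ has the same degree over $E$ as $w_{n}$. So $\sigma$ carries the minimal polynomial of $w_{n}$ to that of $\sigma w_{n}$. The mean of the conjugates of $w_{n}$ is therefore a solution of \eqref{wn} in $E$, and it equals $w_{n}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{weight}]
Put $b=\partial F/F$. By Theorem \ref{main}, there are three cases.

Suppose first that $f$ is hypertranscendental. Then $E=K(y,\partial y,\ldots)$ has infinite transcendence degree, while $K_{1}=K(b,\partial b,\ldots)$ has finite transcendence degree. So $y$ satisfies no algebraic differential equation over $K_{1}$, and $y,\partial y,\ldots$ are algebraically independent over $K_{1}$. Now $w_{n}=(y\partial)^{n-1}(yb)$ is a polynomial in these variables with coefficients in $K_{1}$, and the coefficient of $y^{n-1}\partial^{n-1}y$ is $b$. For $n$ as in Lemma \ref{some}, this polynomial is a rational function over $K$. Hence $b\in K$.

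Suppose next that $q\in K$, so that $E=K$. If $n\ge2$ and $w_{n}\in K$, then $\beta=dw_{n-1}=w_{n}\,dq/q$ lies in $\Omega_{K}$, and \eqref{wn} gives $\sigma\beta-N^{1-n}\beta\in dK$. By Lemma \ref{abel}(1), $w_{n-1}\in K$. Descending from Lemma \ref{some}, we find that $w_{1}\in K$, and again $b\in K$.

In both of these cases, $\beta=dF/F$ lies in $\Omega_{K}$ and satisfies \eqref{cob} with $\kappa=0$. Lemma \ref{abel}(2) shows that $F\in K$.

Finally, suppose that $j\in K$. The series $j,\delta j,\delta^{2}j$ are algebraically independent \cite{Mah}. So $E$ has transcendence degree three, and we have the derivations $v_{1},v_{2}$ of Theorem \ref{schwarz}. Also $u\notin K$, since otherwise $\delta y=uy^{2}$ would give $E=K(y)$. From \eqref{sl2} and induction on $n$,
\begin{align*}
v_{1}\mu_{n}=-n\mu_{n},\qquad v_{2}\mu_{1}=0,\qquad v_{2}\mu_{n}=n(n-1)\mu_{n-1}\quad(n\ge2).
\end{align*}
If $n\ge2$ and $w_{n}\in E$, then applying $v_{2}$ to \eqref{wn} gives
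\begin{align*}
N^{n-1}\sigma(v_{2}w_{n})=v_{2}w_{n}+n(n-1)\mu_{n-1}.
\end{align*}
By uniqueness, $w_{n-1}=v_{2}w_{n}/(n(n-1))\in E$. Lemma \ref{some} therefore yields $w_{1}\in E$.

Now apply $v_{1}+1$ and $v_{2}$ to \eqref{wn} with $n=1$. By Lemma \ref{eigen}, $v_{1}w_{1}=-w_{1}$ and $v_{2}w_{1}=2\kappa$ for a constant $\kappa$. Equations \eqref{sl2} also give
\begin{align*}
v_{1}y=-y,\qquad v_{2}y=0,\qquad v_{1}(\delta y/y)=-\delta y/y,\qquad v_{2}(\delta y/y)=2.
\end{align*}
So $(w_{1}-\kappa\,\delta y/y)/y$ is killed by $v_{1}$ and $v_{2}$, and lies in $K$. In other words,
\begin{align*}
\beta=\frac{dF}{F}-\kappa\,\frac{dy}{y}\in\Omega_{K}.
\end{align*}
By \eqref{sy}, $\beta$ satisfies \eqref{cob}. Since $u\notin K$, Lemma \ref{abel}(2) shows that $\kappa\in\Q$ and $F\in y^{\kappa}K$. Lastly, $y=\delta j/\partial j$ and $(\delta j)^{2}=j(j-1728)E_{4}$. Hence $F\in E_{4}^{k/4}K$ with $k=2\kappa$, and $F\in K$ if $k=0$.
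\end{proof}

Every rational weight occurs in Theorem \ref{weight}, as one sees by taking $f=j$ and $F=E_{4}^{k/4}$.

\section{Modular equations and mean iterations} \label{s6}
We first deduce the two corollaries stated in Section \ref{s1}.

\begin{proof}[Proof of Corollary \ref{degree}]
For nonconstant $g,h\in K$, the quotient $\deg g/\deg h$ does not depend on the surface on which the degrees are computed. It is unchanged when $\sigma$ is applied to both functions. Hence $\deg\sigma g/\deg g$ is the same for all nonconstant $g\in K$. For $g=f$ it equals $\deg_{X}P/\deg_{Y}P$. It equals $N$ if $q\in K$, and it equals $1$ if $j\in K$, because the classical modular equation is symmetric. The claim now follows from Theorem \ref{main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{theory}]
Let $f$ be a nonconstant quotient of two of the $g_{i}$. It is differentially algebraic and satisfies an equation \eqref{mult}, and $K$ contains all the quotients. By Theorem \ref{main}, $K$ contains $q$ or $j$. It cannot contain both, since $j$ is transcendental over $\C(q)$. As $g_{1}$ and $f$ are both differentially algebraic in $q$, the series $g_{1}$ is differentially algebraic with respect to $d/df$. Now apply Theorem \ref{weight} to $F=g_{1}$.
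\end{proof}

\begin{proof}[Proof of Theorem \ref{agm}]
Write $s_{n+1}=\phi(s_{n})$, where
\begin{align*}
\phi(s)=1-\frac{M_{2}(1,1-s)}{M_{1}(1,1-s)}.
\end{align*}
The limit $L(s)=\prod_{n\ge0}M_{1}(1,1-s_{n})$ is holomorphic near $s=0$, and
\begin{align} \label{fe}
L(s)=M_{1}(1,1-s)\,L(\phi(s)).
\end{align}
By B\"ottcher's theorem, there is a convergent series $f$ with a simple zero at $q=0$ such that $f(q^{N})=\phi(f(q))$. It satisfies an equation \eqref{mult}. By \eqref{fe}, Theorem \ref{weight} applies to $F(q)=L(f(q))$. Since $L$ is not algebraic, there are algebraic functions $J$ and $R$ and a nonzero $k\in\Q$ with
\begin{align*}
j(q)=J(f(q)),\qquad F(q)=R(f(q))\,E_{4}^{k/4}(q).
\end{align*}
The formula for $L$ follows from Fricke's identity $E_{4}^{1/4}={}_{2}F_{1}(\frac1{12},\frac5{12};1;1728/j)$. If $s_{n}=f(q)$, then $J(s_{n})=j(q)$ and $J(s_{n+1})=j(q^{N})$, and these satisfy the modular equation of degree $N$.

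If $M_{1}$ and $M_{2}$ are rational, then $\phi$ is a rational function of degree at least $N$, so $\deg\sigma f/\deg f\ge2$. By the proof of Corollary \ref{degree}, this excludes $j\in K$.
\end{proof}

The arithmetic-geometric mean \eqref{dup} and the cubic iteration \eqref{trip} are instances of Theorem \ref{agm} with $k=-1$. The quintic theta functions \eqref{pent} are an instance of Corollary \ref{theory} with $N=5$ and $k=1/5$.

\end{document}
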